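\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\pd}{projdim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\domdim}{domdim}
\DeclareMathOperator{\repdim}{repdim}
\DeclareMathOperator{\findim}{findim}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}

\title{Representation dimension four and the finitistic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

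\begin{abstract}
Igusa and Todorov proved that algebras of representation dimension at most three have finite finitistic dimension. We show that three cannot be replaced by four. Over every field there is a finite dimensional algebra of representation dimension four, with radical fourth power zero, whose finitistic dimension is infinite. In particular, the additional hypothesis in the result of Nguyen, Reiten, Todorov and Zhu on representation dimension four cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a field, $D=\Hom_k(-,k)$, and $\Lambda$ a finite dimensional $k$-algebra. Modules are finitely generated left modules. We write $\findim\Lambda$ for the supremum of the finite projective dimensions of $\Lambda$-modules. The representation dimension $\repdim\Lambda$ is the least global dimension of $\End_\Lambda(M)^{op}$, where $M$ runs through the generator-cogenerators \cite{A}. It is always finite \cite{I}, and it takes arbitrarily large values \cite{R}.

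Igusa and Todorov \cite{IT} proved that $\findim\Lambda<\infty$ if $\repdim\Lambda\le3$. Wei \cite{W} extended their method to the class of Igusa--Todorov algebras. Nguyen, Reiten, Todorov and Zhu \cite[Section 3.3]{NRTZ} took up the next case. Suppose that $\Gamma=\End_\Lambda(M)^{op}$ has global dimension $4$, and let $T_\cC$ be the tilting $\Gamma$-module which is generated and cogenerated by projective-injective modules. They showed that $\findim\Lambda<\infty$ provided that $\pd\tau T_\cC\le 3$.

The Finitistic Dimension Conjecture was recently disproved by OpenAI \cite{O}, with an algebra over $\mathbb C$. That counterexample does not say at which representation dimension the conjecture starts to fail. In this paper we determine this value.

\begin{thm*}\label{main}
Over every field $k$ there is a finite dimensional algebra $\Lambda$ with
$$\rad^4\Lambda=0,\qquad \repdim\Lambda=4,\qquad \findim\Lambda=\infty.$$
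Hence the Finitistic Dimension Conjecture holds for all algebras of representation dimension at most $d$ if and only if $d\le3$.
\end{thm*}

The bound on the radical is also optimal, since algebras with radical cube zero have finite finitistic dimension \cite{GZ}. For the tilting module of \cite{NRTZ} we obtain:

\begin{thm*}\label{tilt}
Over every field there is an algebra $\Gamma$ with $\gldim\Gamma=4$ and $\domdim\Gamma\ge2$, and a projective-injective $\Gamma$-module $\widetilde Q$, such that $\End_\Gamma(\widetilde Q)^{op}$ has infinite finitistic dimension. For this algebra $\pd\tau T_\cC=4=\gldim\End_\Gamma(T_\cC)^{op}$.
\end{thm*}

Section \ref{bound} gives a criterion for representation dimension at most four. It builds on Auslander's use of truncated projective modules \cite{A}. The main construction is in Section \ref{construction}. It replaces an arbitrary graded algebra $B=B_0\oplus B_1\oplus B_2\oplus B_3$, where $B_0$ is a product of copies of $k$, by an algebra of representation dimension at most four whose projective resolutions reproduce those of $B$.

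In Section \ref{input} we supply a suitable algebra $B$. Three ideas there come from \cite{O}: iterating the passage to the image of an idempotent over a finitely presented algebra, replacing that image by a mapping cone, and encoding a quadratic presentation in a quiver. We need a graded algebra of the above form over an arbitrary field, so we give a different construction, with full proofs.

\section{Resolutions by a generator}\label{bound}

We call a finite dimensional graded algebra $A=A_0\oplus A_1\oplus A_2\oplus A_3$ \textbf{short} if $A_0$ is a product of copies of $k$. It need not be generated in degree one. The elements of $e_yA_1e_u$ are called \textbf{arrows} from $u$ to $y$. If there is a nonzero one, $y$ is a \textbf{target} of $u$. Tensor products of $A_0$-modules are taken over $A_0$.

Let $S_w$ be the simple module at a vertex $w$ and $I_w=D(e_wA)$ its injective envelope. We call $D(e_wA_j)$ the \textbf{$j$-th layer} of $I_w$, and use the same numbering for its graded subquotients. Let $R_w\subseteq I_w$ be the sum of the layers $0$ and $1$, and put $Z_w=I_w/S_w$.

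For a generator $G$, we write $G\text{-}\dim X\le m$ if there is an exact sequence $0\to G_m\to\dots\to G_0\to X\to0$ with $G_j\in\add G$ which stays exact under $\Hom(G,-)$. By the horseshoe lemma, this property is closed under $\Hom(G,-)$-exact extensions. If $M$ is a generator-cogenerator and $M\text{-}\dim X\le2$ for all $X$, then $\gldim\End(M)^{op}\le4$; see \cite{A}.

\subsection{Adding sources}
We first show how to pass from a generator to a generator-cogenerator.

\begin{prop}\label{sources}
Let $A$ be a short algebra and $G$ a generator. Assume that
\begin{enumerate}
\item $G\text{-}\dim X\le2$ for all $A$-modules $X$,
\item $G\text{-}\dim R_w\le1$ and $G\text{-}\dim Z_w\le1$ for all $w$,
\item $I_w/R_w\in\add G$ for all $w$.
\end{enumerate}
Let $\Lambda$ be obtained from $A$ by adding, for each $w$, a source $w^*$ whose projective module $P_{w^*}$ has radical $R_w$. Then $\repdim\Lambda\le4$, $\rad^4\Lambda=0$ and $\findim\Lambda\ge\findim A$.
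\end{prop}

\begin{proof}
The last two assertions hold because $\rad^2R_w=0$ and projective $A$-modules stay projective over $\Lambda$.

A $\Lambda$-module $\widetilde X$ consists of an $A$-module $X$, vector spaces $X_{v^*}$, and maps $R_v\otimes_kX_{v^*}\to X$. The indecomposable injectives are the simples $S_{v^*}$ and the modules $\widetilde I_w$ given by $I_w$ and the spaces $\Hom_A(R_v,I_w)$. A non-injective map $R_v\to I_w$ has semisimple image, so its image lies in $S_w$. Hence $\widetilde I_w/S_w$ is the direct sum of some modules $S_{v^*}$ and a module $\widetilde Z_w$, which consists of $Z_w$ and one further basis vector $z_w$ at $w^*$. Moreover $\widetilde Z_w/\Lambda z_w=I_w/R_w$. Consider the generator-cogenerator
$$M=G\oplus\bigoplus_w(P_{w^*}\oplus\widetilde Z_w)\oplus D\Lambda .$$
By (3), every map from $M$ to an $A$-module factors through $\add G$. So $M\text{-}\dim K\le G\text{-}\dim K$ for all $A$-modules $K$.

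Let $\widetilde X$ be indecomposable and not injective. For each $w$, choose maps $\widetilde Z_w\to\widetilde X$ whose values at $z_w$ form a basis of the space of all such values. Complete this to a basis of $X_{w^*}$ using maps $P_{w^*}\to\widetilde X$. Together these give a map $V\to\widetilde X$ which is bijective at all new vertices. Let $E\to X$ be a right $\add G$-approximation with kernel $K'$, chosen by (1) so that $G\text{-}\dim K'\le1$.

The map $f\colon V\oplus E\to\widetilde X$ is a right $\add M$-approximation. Indeed, there are no nonzero maps $S_{v^*}\to\widetilde X$, and any map $\widetilde I_w\to\widetilde X$ factors through $\widetilde Z_w$. Modulo maps factoring through $V$, a map from $\widetilde Z_w$ kills $z_w$, and then it factors through $E$ by (3).

The kernel $K$ of $f$ is an $A$-module. Pulling back $E\to X$ gives a $\Hom(G,-)$-exact sequence $0\to K'\to K\to V|_A\to0$. Here $V|_A$ is a sum of modules $R_w$ and $Z_w$. By (2) we get $G\text{-}\dim K\le1$, and so $M\text{-}\dim\widetilde X\le2$.
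\end{proof}

\subsection{A generator with resolutions of length two}\label{generator}
Suppose that the targets of each vertex $y$ are divided into at most three sets. This gives a decomposition $A_1e_y=O_y^1\oplus O_y^2\oplus O_y^3$ into \textbf{blocks}, some of which may be zero. For a vector space $W$ with subspaces $W_1,W_2,W_3$, put
$$L_y(W)=W\oplus\bigoplus_{i=1}^3O_y^i\otimes_kW/W_i .$$
This is an $A$-module generated by $W$ at the vertex $y$ and killed by $A_{\ge2}$. Triples of subspaces are of finite representation type, so there is a module $L$ such that $\add L$ contains all $L_y(W)$ and $L$ is a sum of such modules. All simple modules lie in $\add L$. For an ideal $\fa\subseteq A_3$, to be chosen below, let
$$G=A\oplus A/\fa\oplus A/A_3\oplus L .$$

\begin{lem}\label{two}
If $A_{\ge2}X=0$, then $X$ has a right $\add G$-approximation $E\to X$ with $E\in\add L$ and semisimple kernel. In particular $G\text{-}\dim X\le1$.
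\end{lem}

\begin{proof}
Equip $e_yX$ with the three subspaces killed by the blocks $O_y^i$, and let $E=\bigoplus_yL_y(e_yX)$. Every map $L_y(W)\to X$ factors through $E$. So do the maps from the other summands of $G$, because $E\to X$ is onto and $A_{\ge2}E=0$. Let $x+r$ be in the kernel, with $x\in\bigoplus_y e_yX$ and $r\in A_1E$. The image of $x$ lies in $A_1X$, so it is killed by all arrows. Then $x$ is killed by all arrows in $E$ as well.
\end{proof}

\begin{defn}\label{free}
We say that $A$ has \textbf{free tops} if there are sets of vertices $\Sigma_u$ with the following property. Each $I_w/R_w$ is a direct sum of simple modules in layer $2$ and of modules
$$kt\oplus\bigoplus_{y\in\Sigma}e_yA_1e_u\otimes_k t ,$$
where $t$ lies in layer $3$ at a vertex $u$, and either $\Sigma$ is the set of all vertices ($t$ is \textbf{full}) or $\Sigma=\Sigma_u$ ($t$ is \textbf{partial}). In this case we let $\fa\subseteq A_3$ be the annihilator of the partial generators under the pairing of $e_wA_3$ with layer $3$ of $I_w$.
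\end{defn}

\begin{lem}\label{all}
If $A$ has free tops, then $G\text{-}\dim X\le2$ for all $A$-modules $X$.
\end{lem}

\begin{proof}
Let $X'=\ann_XA_{\ge2}$, and let $E'\to X'$ be as in Lemma \ref{two}. Choose $A_0$-complements $X_1,X_2,X_3$ for the three steps of the chain
$$X\supseteq\ann_X\fa\supseteq\ann_XA_3\supseteq X'+A_{\ge1}X ,$$
and consider the surjection
$$E=(A\otimes X_1)\oplus(A/\fa\otimes X_2)\oplus(A/A_3\otimes X_3)\oplus E'\longrightarrow X .$$
Maps from $L$ land in $X'$. Since $A_3$ kills $A_{\ge1}E$, an element of $X$ killed by $A_3$ or by $\fa$ lifts to an element of $E$ with the same property. So this map is a right $\add G$-approximation. Its kernel $K$ lies in $A_{\ge1}E+E'$. By Lemma \ref{two} it is enough to show that $A_{\ge2}K=0$.

Let $z\in e_yK$. Then $A_{\ge2}z=A_2p$, where $p$ is the component of $z$ in $e_yA_1\otimes(X_1\oplus X_2)$. Write $p=\sum_ja_j\otimes x_j$, where the arrows $a_j\colon u_j\to y$ form a basis of $e_yA_1$. Put $\mathfrak c_j=A_3e_{u_j}$ if $y\in\Sigma_{u_j}$, and $\mathfrak c_j=\fa e_{u_j}$ otherwise. Dualizing Definition \ref{free} shows that
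$$A_2e_y\longrightarrow\bigoplus_j\mathfrak c_j,\qquad b\longmapsto(ba_j)_j ,$$
is well defined and onto. Hence $A_2p=\sum_j\mathfrak c_j\otimes x_j$. This lies in $K$, so $\mathfrak c_jx_j=0$ in $X$ for each $j$. If $y\in\Sigma_{u_j}$, this forces $x_j=0$. Otherwise it forces $x_j\in X_2$. In both cases $\mathfrak c_j\otimes x_j=0$ in $E$.
\end{proof}

\section{Lowering the representation dimension}\label{construction}

Throughout this section $B$ is a short algebra. We construct a short algebra $A$ to which Proposition \ref{sources} applies, and compare projective resolutions over $A$ and $B$.

The plan is as follows. To obtain free tops we enlarge the injective modules by fibre products. This creates a surplus submodule, which has to be cancelled by the injective at a later vertex, and the cancellation creates new surplus. We repeat each vertex of $B$ many times so that this process can terminate. Auxiliary vertices ensure that condition (2) of Proposition \ref{sources} holds along the way.

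\subsection{An algebra of complexes}
Call a pair of integers $(n,s)$ \textbf{admissible} if
$$20(n-2)\le s\le20(n+1).$$
We call $n$ the \textbf{level}, $s$ the \textbf{time}, and $n+s$ the \textbf{height}. At a time $20q<s<20(q+1)$ the admissible levels are $q,q+1,q+2$. At time $20q$ they are $q-1,q,q+1,q+2$.

Let $C$ be the locally finite dimensional algebra whose modules are the complexes $\cdots\to X^s\to X^{s+1}\to\cdots$ of graded $B$-modules in which the component $X^s_n$ vanishes unless $(n,s)$ is admissible. Its vertices are the triples $w=(i,n,s)$, with $i$ a vertex of $B$ and $(n,s)$ admissible. We grade $C$ by difference of heights. We call $w$ \textbf{active} if $(n+1,s)$ is admissible, and \textbf{passive} otherwise. We call $w$ \textbf{initial} if $(n,s-1)$ is not admissible; otherwise we put $w^-=(i,n,s-1)$.

Let $I^C_w$ be the injective $C$-module at $w$ and $Z^C_w=I^C_w/S_w$. The part $H^C_w$ of $I^C_w$ at time $s$ is the graded injective $B$-module at $i$, with socle in level $n$, cut down to the admissible levels. Let $T^C_w\subseteq H^C_w$ be the part in those levels which are still admissible at time $s+1$. Then $I^C_w=H^C_w$ if $w$ is initial, and $I^C_w/H^C_w\cong T^C_{w^-}$ otherwise. The following facts can be read off from this description.
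\begin{enumerate}
\item[(C1)] We have $C_{\ge4}=0$. Layer $3$ of $I^C_w$ is zero if $s>20(n-1)$. In all cases it lies at active vertices of level at least $n-3$, whose targets are active and have time at most $s$.
\item[(C2)] The composition factors of $H^C_w/S_w$ lie at active vertices of time $s$ and level less than $n$.
\item[(C3)] A product of two arrows is zero if it stays in one level or starts at a passive vertex.
\end{enumerate}

Everything below is invariant under the shift $(n,s)\mapsto(n+1,s+20)$, which raises heights by $21$. Dividing by this shift gives finite dimensional short algebras. We use the same letters for the quotients. Their graded modules are the modules over the algebras before the division. Different layers of an indecomposable injective lie at different vertices, also after the division.

\subsection{The algebra $A$}
A short algebra can be defined by prescribing the modules $Z_w$. Layers $1$ and $2$ determine the algebra modulo its part of degree three. Associativity then says exactly that each $Z_w$ is a module over this quotient. We define an algebra $A^\circ$ in this way, and then change its quadratic relations.

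\smallskip\noindent\emph{Step 1: auxiliary vertices.}
The vertices and arrows of $C$ are called \textbf{ordinary}. For each active vertex $u$ we add a \textbf{bypass} vertex $\bar u$ and one arrow $z_u\colon u\to\bar u$. For each ordinary $x$ whose level is larger than that of $u$, we add the space
$$\Rel(u,x)=\ker\big(e_xC_1\otimes C_1e_u\to e_xC_2e_u\big)$$
as the space of arrows $\bar u\to x$. For each passive or bypass vertex $y$ we add a \textbf{guard} vertex $y^+$ and one arrow $y\to y^+$. All arrows raise the height by one. An auxiliary vertex is given the level and time of the ordinary vertex from which it is derived.

We put $Z_{\bar u}=S_u$. The module $Z_{y^+}$ has $S_y$ as layer $1$ and has no layer $3$. Its layer $2$ is dual to the arrow $z_u$ if $y=\bar u$, and is dual to the space of arrows from bypass vertices to $y$ if $y$ is passive. Thus these arrows stay linearly independent after composition with $y\to y^+$, and the other arrows into $y$ compose to zero.

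Let $U_y=S_y$ if $y$ is active. If $y$ is passive or a bypass, let $U_y$ be the module of length two with top $S_y$ and socle $S_{y^+}$. Let $F(u,\Sigma)$ be the local module with top $S_u$ and radical
$$\bigoplus_{y\in\Sigma}U_y\otimes_ke_yA^\circ_1e_u ,$$
on whose generator the arrows act in the natural way. We use it in two forms.
\begin{itemize}
\item If $u$ and its ordinary targets are active, $F_u$ is the module in which $\Sigma$ consists of all targets of $u$, including $\bar u$.
\item $F'_u$ is the module in which $\Sigma=\{\bar u\}$ if $u$ is active, $\Sigma$ is the set of ordinary targets if $u$ is a bypass, and $\Sigma=\emptyset$ if $u$ is passive.
\end{itemize}
These are modules by the definition of the $Z_{y^+}$.

\smallskip\noindent\emph{Step 2: ordinary vertices.}
By induction on the time, starting at the initial vertices, we define $Z_w$ together with a submodule $J_w$, the \textbf{surplus}. It will be a direct sum of modules $U_y$ with their tops in layer $2$. We write $\widehat J_w$ for its preimage in $I_w$.

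If $w$ is initial, let $Y_w=Z^C_w$. Otherwise let $Y_w$ be the pushout of $Z^C_w$ and $\widehat J_{w^-}$ along their common submodule $S_{w^-}$. Layer $3$ of $Y_w$ is the direct sum of layer $3$ of $Z^C_w$ and the top of $J_{w^-}$. Take one copy of $F_u$ for each composition factor $S_u$ of the first summand, and one copy of $F'_u$ for each factor $S_u$ of the second. Let $F^w$ be the direct sum of these. Both $Y_w$ and $F^w$ map onto layer $3$ of $Y_w$. Let $Z^\flat_w$ be their fibre product over it, and put $J_w=\rad F^w$. So we have an exact sequence
$$0\to J_w\to Z^\flat_w\to Y_w\to0 .$$
Finally let
$$Z_w=Z^\flat_w\oplus\bigoplus_uS_{\bar u}\otimes_kD\Rel(u,w),$$
where the semisimple summand lies in layer $1$.

The part of $Z_w$ in layers $1$ and $2$ contains that of $Z^C_w$ as a direct summand. Hence $C/C_3$ is a quotient of $A^\circ/A^\circ_3$. Therefore $Z^C_w$, $Y_w$ and $Z_w$ are modules over $A^\circ/A^\circ_3$, and $A^\circ$ is well defined. The only arrows not listed in Step 1 start at guards. They play no part in the definition of $F^w$, so the recursion is not circular. A linear combination of products of two ordinary arrows is zero in $A^\circ$ if and only if it is zero in $C$.

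\smallskip\noindent\emph{Step 3: rerouting the relations.}
Let $A=A^\circ\oplus\bigoplus_{u,x}\Rel(u,x)$. The new summand has degree two, and its products with $A_{\ge1}$ are zero. Choose projections $\pi\colon e_xC_1\otimes C_1e_u\to\Rel(u,x)$. We add $\pi(b\otimes a)$ to the product of ordinary arrows $b$ and $a$ whenever $\Rel(u,x)$ is defined for their endpoints. The product of an arrow $r\in\Rel(u,x)$ from $\bar u$ to $x$ with $z_u$ is defined to be $r$, taken in the new summand. Products of three arrows do not change, so $A$ is associative.

From now on $I_w$ and $Z_w$ refer to $A$. For ordinary $w$, the only change is that layer $2$ acquires the summands $S_u\otimes_kD\Rel(u,w)$. Let $I^\flat_w\subseteq I_w$ be the preimage of $Z^\flat_w$. Then
\begin{equation}\label{flat}
I_w/I^\flat_w\cong\bigoplus_uI_{\bar u}\otimes_kD\Rel(u,w).
\end{equation}

\begin{lem}\label{surplus}
Let $w=(i,n,s)$. The composition factors of $J_w$ have time at most $s$, and $J_w=0$ if $s\ge20(n-1)+10$.
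\end{lem}

\begin{proof}
A summand $U_y$ of $J_w$ arises in one of two ways. It may come from layer $3$ of $Z^C_w$. Then $s\le20(n-1)$, and $y$ has level at least $n-3$ and time at most $s$, by (C1). Or it may come from a summand $U_z$ of $J_{w^-}$. Then either $z$ is active and $y=\bar z$, or $z$ is a bypass and $y$ is an ordinary target of $z$. In the last case the level increases, and the time increases by at most one. The first assertion follows by induction.

Suppose that $J_w\ne0$ for $s=20(n-1)+10$. Tracing a summand back gives a sequence of at least $11$ vertices in which no level occurs more than twice. Their times are less than $20n$, so their levels lie between $n-3$ and $n+1$. This is impossible. For larger $s$ no new surplus arises, by (C1).
\end{proof}

The lemma implies that every nonzero element of $e_wAe_u$ has the time of $u$ at most that of $w$.

\subsection{The representation dimension}
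The arrows starting at an ordinary vertex $y$ fall into three blocks: those which raise the level, the ordinary one which raises the time, and the one ending at $\bar y$ or $y^+$. At an auxiliary vertex we use a single block.

\begin{prop}\label{repdim}
The algebra $A$ has free tops, and the generator $G$ of Section \ref{generator} satisfies the three conditions of Proposition \ref{sources}.
\end{prop}

\begin{proof}
Let $w$ be ordinary. The generators coming from $Z^C_w$ are full. Those coming from $J_{w^-}$ are partial, where $\Sigma_u=\{\bar u\}$ for active $u$, $\Sigma_u=\{u^+\}$ for passive $u$, and $\Sigma_u$ consists of all targets for a bypass $u$. The required freeness comes from $F^w$ at targets which are not guards, and from $\widehat J_{w^-}$ at guards. For auxiliary $w$ there is no layer $3$. So $A$ has free tops, and Lemma \ref{all} gives condition (1). Each $\Sigma_u$ corresponds to a sum of blocks, which gives condition (3).

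Lemma \ref{two} applies to all $R_w$, and to $Z_w$ for auxiliary $w$. It remains to show that $G\text{-}\dim Z\le1$ for $Z=Z_w$ with $w$ ordinary. Write $Z^j$ for its layers. We use three observations.
\begin{enumerate}
\item[(a)] No nonzero element of $Z^3$ is killed by $A_2$. At an active vertex $u$, the path $u\to\bar u\to\bar u^+$ acts injectively. At the other vertices, $Z^3$ is identified with a subspace of layer $2$ of $I_{w^-}$, and the socle $S_{w^-}$ is a submodule of $Y_w$.
\item[(b)] If $y$ is auxiliary, then $e_yA_1\otimes Z^3\to e_yZ^2$ is bijective, and no nonzero element of $e_yZ^2$ is killed by $A_1$. At a bypass, $e_yZ^2$ consists of the tops of the summands $U_y$ of $J_w$, one for each generator at the vertex preceding $y$. At a guard, it is the part at $y$ of layer $1$ of $\widehat J_{w^-}\subseteq I_{w^-}$.
\item[(c)] Let $u$ be a vertex which is not a guard, and let $y$ run through its ordinary targets. Each multiplication map $O^i_y\otimes_ke_yA_1e_u\to A_2$ is zero or injective, and the sum of the images is direct. Indeed, if $u$ is active, the paths to ordinary vertices of larger level are linearly independent by Step 3. If $u$ is a bypass, the paths to guards are linearly independent by Step 1. All other paths in question are zero, by (C3) and Steps 1 and 2.
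\end{enumerate}
Equip $e_yZ^2$ with the subspaces killed by the three blocks, and consider
$$E=(A/A_3\otimes Z^3)\oplus\bigoplus_{y\text{ ordinary}}L_y(e_yZ^2)\oplus Z^1\longrightarrow Z .$$
This map is onto by (b), and $A_3E=0$, so maps from $A$, $A/\fa$ and $A/A_3$ factor through it. By (a), a map from $L$ lands in $Z^2\oplus Z^1$. It factors through $E$ by construction if its generators lie in $Z^1$ or at an ordinary vertex of $Z^2$. At an auxiliary vertex $y$, the indecomposable summands of $L$ are $Ae_y/A_{\ge2}e_y$ and $S_y$, and the factorization follows from (b). So $E\to Z$ is a right $\add G$-approximation.

Its kernel $K$ is graded and has no layer $3$. By (b), layer $2$ of $K$ lies at ordinary vertices. By (c), the submodule of $E$ generated by the ordinary vertices in layer $2$ has the form $\bigoplus_yL_y(W_y)$. Subspaces $W'_y\subseteq W_y$ generate the submodule $\bigoplus_yL_y(W'_y)$, where $W'_y$ carries the induced triple of subspaces. Hence $K$ is the direct sum of a module of this form and a semisimple module in layer $1$. Therefore $K\in\add L$.
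\end{proof}

\subsection{Projective resolutions}
We consider the following condition on the short algebra $B$.
\begin{enumerate}
\item[$(*)$] For every $q$ there is a complex $N$ of graded $B$-modules, concentrated in internal degrees $0,1,2$ and homological degrees $0,\dots,3$, whose minimal graded projective resolution is bounded and has a generator of internal degree at least $q$.
\end{enumerate}

\begin{thm}\label{transfer}
If $B$ satisfies $(*)$, then $\findim A=\infty$.
\end{thm}

\begin{proof}
Let $N$ be as in $(*)$, with minimal resolution $P$. Place $N$ at time $1$, where the admissible levels are $0,1,2$. Through the quotient $C/C_3$ it becomes a complex of graded $A$-modules. Put $g(Y)=D\RHom_A(N,Y)$, computed with graded modules. Then $g(I_v)=e_vN$. By \eqref{flat}, $g(I^\flat_w)=0$ for all ordinary $w$ of time at least $2$.

\smallskip\noindent\emph{Step 1: a family of bimodules.}
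For ordinary $w$, the part of $I^C_w$ in layers $0,1,2$ is a submodule of $I^\flat_w$. Put $H_w=I^\flat_w$ if $w$ is initial, and $H_w=H^C_w+\widehat J_w$ otherwise. Put $T_w=T^C_w+\widehat J_w$ if the level of $w$ is admissible at the next time, and $T_w=0$ otherwise. In the latter case $J_w=0$ by Lemma \ref{surplus}. The construction gives
\begin{equation}\label{HT}
H_w/T_w\cong H^C_w/T^C_w,\qquad\text{and}\qquad I^\flat_w/H_w\cong T_{w^-}\ \text{ if $w$ is not initial.}
\end{equation}

Let $v,w$ have the same time, and let $b\in B$ be an element of positive degree leading from $v$ to $w$. The induced map $I^C_w\to I^C_v$ kills $S_w$ and $S_{w^-}$, and its image lies in layers $0,1,2$. So we can let $b$ act as the composite
$$I^\flat_w\to Y_w\to Y_w/\widehat J_{w^-}=Z^C_w/S_{w^-}\to I^\flat_v ,$$
where the terms involving $w^-$ are omitted if $w$ is initial. These maps are $A$-linear and compose as in $B$. They preserve the submodules $H_w$ and $T_w$, and are compatible with \eqref{HT}. Summing over the vertices of time $s$, we obtain $A$-$B$-bimodules $T^s\subseteq H^s$. Then $X^s=g(H^s)$ is a complex of graded $B$-modules.

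\smallskip\noindent\emph{Step 2: computation of $X^s$.}
The projective resolution of $N$ over $A$ lives at times $\ge1$, while $T^0$ lives at times $\le0$. So $g(T^0)=0$. By \eqref{flat} and \eqref{HT}, the natural map $DN=\Hom_A(N,H^1)\to\RHom_A(N,H^1)$ is a quasi-isomorphism. Thus $X^1\cong N$.

For $s\ge2$, the second isomorphism in \eqref{HT} shows that $X^s$ is a shift of $g(T^{s-1})$. Here we use that $g(H_w)=0$ for initial $w$. If $20\nmid s$, then $T^s=H^s$. If $s=20m$, then $H_a=S_a$ for the vertices $a=(i,m-1,s)$, and $H^s/T^s\cong\bigoplus_iS_{(i,m-1,s)}\otimes_kD(Be_i)$. Applying $g$ gives a triangle
$$B\otimes X^s_{m-1}\longrightarrow X^s\longrightarrow g(T^s)\longrightarrow ,$$
in which the first map is the identity in degree $m-1$. It follows by induction that, for $20m<s\le20(m+1)$, the complex $X^s$ is isomorphic to a shift of the quotient of $P$ by its summands generated in degrees less than $m$. In particular $X^{20q+1}\ne0$, and $X^s=0$ for all large $s$.

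\smallskip\noindent\emph{Step 3: the resolution of $N$ over $A$ is bounded.}
Say that a vertex $v$ \textbf{occurs} if $g(S_v)\ne0$, that is, if $Ae_v$ is a summand of the minimal resolution of $N$. We work at large heights, where $g(I_v)=0$ for all $v$ and $g(H_w)=0$ for all ordinary $w$.

An active vertex $w$ of time $20m+r$ with $10\le r\le19$ has $H_w=H^C_w$, by Lemma \ref{surplus}. By (C2) and induction on the level, it does not occur. This applies to all active vertices with height in one of the intervals $[21m+12,\,21m+19]$.

Now suppose that an ordinary vertex $w$ of height $h$ occurs. Then $g(H_w/S_w)\ne0$. The module $H_w/S_w$ is filtered by simples at active vertices and by modules $U_y$ with $y$ passive or a bypass. For such $y$, the quotient $I_{y^+}/U_y$ is semisimple and lies at active or bypass vertices. Also $I_{\bar u}/S_{\bar u}=S_u$. Hence some active vertex with height in $[h-4,\,h-1]$ occurs. Repeating this argument leads into one of the above intervals, which is a contradiction.

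So no ordinary vertex of large height occurs. The same then holds for bypasses and guards, by the description of their injectives. The differential of a minimal resolution strictly lowers the height of generators, so the resolution is bounded.

\smallskip\noindent\emph{Step 4: the resolution is long.}
Since $X^{20q+1}\ne0$, some composition factor of $H^{20q+1}$ occurs, and its height is at least $21q-2$. The complex $N$ lives at heights at most $3$, and $A_{\ge4}=0$. So the term of homological degree $j$ in its minimal resolution is generated at heights at most $3+3j$. Hence the resolution has a nonzero term in some degree $j\ge7q-2$. The cokernel of its differential from degree $4$ to degree $3$ is therefore a module of finite projective dimension at least $7q-5$. As $q$ is arbitrary, $\findim A=\infty$.
\end{proof}

\section{A short algebra with long resolutions}\label{input}

It remains to find a short algebra satisfying $(*)$.

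\subsection{An operation which shortens modules}
Let $R$ be the $k$-algebra with generators $x,y,h,g,\lambda$, where $\lambda$ is central, and relations
\begin{gather*}
xyx=x,\qquad yxy=y,\qquad xh=\lambda(h-1)x,\qquad hy=\lambda y(h-1),\\
gh=hg=xy,\qquad hxy=h.
\end{gather*}
The elements $e=yx$ and $f=xy$ are idempotents. We have $eh=\lambda y(h-1)x=he$ and $fh=hf=h$. Hence $(1-f)ef=(1-f)heg=0$, and similarly $fe(1-f)=0$. So $e$ commutes with $f$.

For each of the five generators $a$, put $\alpha(a)=eae$. Then $\alpha(x)=ex$, $\alpha(y)=ye$ and $\alpha(h)=he$, and
$$\alpha(x)\alpha(y)=\alpha(g)\alpha(h)=\alpha(h)\alpha(g)=ef .$$
The remaining relations follow from these formulas, so $\alpha$ is a unital homomorphism $R\to eRe$. There is also a homomorphism $\varepsilon\colon R\to k$ sending $\lambda$ to $1$ and $x,y,h,g$ to $0$.

Fix $n$. Choose $\lambda\ne0$ in a finite extension $K$ of $k$ such that the elements $h_0=0$, $h_{j+1}=1+\lambda^{-1}h_j$ are nonzero for $0<j<n$. This excludes only finitely many values of $\lambda$. For $m\le n$, let $N_m$ have $K$-basis $v_0,\dots,v_{m-1}$, and put $v_{-1}=v_m=0$. It is an $R$-module with
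$$xv_j=v_{j+1},\quad yv_j=v_{j-1},\quad hv_j=h_jv_j,\quad gv_0=0,\quad gv_j=h_j^{-1}v_j\ \ (j>0).$$
The space $eN_m$, with $R$ acting through $\alpha$, is $N_{m-1}$.

For a complex $N$ of $R$-modules, let $\Phi(N)=N\oplus N[1]$ be the cone of $1-e\colon N\to N$, taken as a complex of vector spaces. Let $i\colon N\to\Phi(N)$ be the inclusion. Let $p\colon\Phi(N)\to N$ be $e$ on $N$ and zero on $N[1]$. Both are chain maps, and $pi=e$. The inclusion $\eta$ of $N[1]$ is a null-homotopy of $i(1-e)$, and $p\eta=0$. The formula
$$\varphi(a)=i\alpha(a)p+\varepsilon(a)(1-iep)$$
makes $\Phi(N)$ a complex of $R$-modules. That $\varphi$ respects the relations follows from the relations of $R$ and $pi=e$ alone.

The complex $\Phi(N)$ is the direct sum of $eN$, with $R$ acting through $\alpha$, and a complex on which $R$ acts through $\varepsilon$. It is acyclic if $N$ is acyclic or if $R$ acts on $N$ through $\varepsilon$. Therefore
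\begin{equation}\label{die}
\Phi^r(N_n)\ \text{ is not acyclic for } r<n,\ \text{ and is acyclic for } r>n.
\end{equation}

\subsection{The algebra $B$}
After adding generators for subwords, $R$ has a finite set $\mathcal G$ of generators and a finite set $\mathcal R$ of relations of degree at most two, with $e\in\mathcal G$ and $e-e^2\in\mathcal R$. Let $Q$ be the quiver with vertices $0,1$, loops $\mathcal G$ at $0$, and arrows $i\colon0\to1$ and $p\colon1\to0$. Put $\mathcal R'=\mathcal R\cup\{pi-e\}$. Let $W_m$ be the span of the paths of length at most $m$. Paths are composed from right to left, and $1$ denotes a trivial path.

For each $\rho\in\mathcal R'$, fix an expression $\rho=\sum_jb_ja_j$ with $b_j,a_j\in W_1$. We use $e\cdot(1-e)$ for $e-e^2$, and $p\cdot i-1\cdot e$ for $pi-e$. Choose $\ell\ge1$ and representatives $\varphi(a)\in W_\ell$ for $a\in\mathcal G$, and put $\varphi(1)=1$. Let $m$ be a large integer, to be specified below.

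The algebra $B$ has four \textbf{stages} $t\in\mathbb Z/4$, each containing a copy of the two vertices of $Q$. We describe its dual coalgebra. It consists of spaces $V^j_t=D(e_tB_j)$, where $e_t$ is the idempotent of stage $t$, and maps
$$\partial\colon V^2_t\to V^1_t\otimes V^1_{t-1},\qquad
\partial'\colon V^3_t\to V^2_t\otimes V^1_{t-2},\qquad
\partial''\colon V^3_t\to V^1_t\otimes V^2_{t-1}$$
with $(\partial\otimes1)\partial'=(1\otimes\partial)\partial''$.

The spaces $V^2_t$ have bases consisting of the following symbols. Here $b,u,w,w'$ are paths, $a$ is an arrow, and $w=w'a$:
\begin{align*}
\partial d(w)&=w\otimes1-w'\otimes a,&\partial c(\rho)&=\textstyle\sum_jb_j\otimes a_j,&\partial\kappa&=i\otimes(1-e),\\
\partial\mu(b,w)&=b\otimes w-bw\otimes1,&\partial\iota(b,\rho,u)&=b\rho u\otimes1 .
\end{align*}
We extend them linearly, with $d(1)=0$, $\mu(b,1)=0$ and $\mu(b,a)=-d(ba)$. They are distributed as follows, where $|w|$ is the length of $w$.
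$$\begin{array}{c|l|l}
t&V^1_t&\text{basis of }V^2_t\\\hline
1&\langle1_0,\mathcal G,i\rangle&d(a)\ (a\in\mathcal G),\quad c(\rho)\ (\rho\in\mathcal R),\quad\kappa\\
2&W_1&d(a)\ (a\in\mathcal G\cup\{i\}),\quad c(\rho)\ (\rho\in\mathcal R')\\
3&W_\ell&d(w)\ (1\le|w|\le\ell),\quad c(\rho)\ (\rho\in\mathcal R')\\
4&W_m&d(w)\ (1\le|w|\le m),\quad\mu(b,w)\ (2\le|w|\le\ell,\ |bw|\le m),\\
&&\iota(b,\rho,u)\ (\rho\in\mathcal R',\ |b|+2+|u|\le m)
\end{array}$$

The elements of $V^1_1$ start at the vertex $1$ of stage $4$. Accordingly, in the formulas for $t=1,2$, a tensor factor $a$ which lies in stage $3$ or $4$ is read as $\varphi(a)$. A factor $d(a)$ or $c(\rho)$ which lies in stage $4$ is read as a fixed element of $V^2_4$ with boundary $(\varphi\otimes\varphi)\partial d(a)$ or $(\varphi\otimes\varphi)\partial c(\rho)$. Such elements exist when $m$ is large. Indeed, each of these finitely many tensors $\sum b\otimes w$ has $\sum bw$ in the ideal generated by $\mathcal R'$, and
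$$\textstyle\sum b\otimes w=\sum\partial\mu(b,w)+(\sum bw)\otimes1 .$$

The space $V^3_t$ has one basis element for each basis element of $V^2_t$ of type $c$, $\mu$ or $\iota$. We list $\partial'$ on the left and $\partial''$ on the right, where $w=w'a$ and $u=u'a$:
{\small
\begin{align*}
&c(\rho)\otimes1-\textstyle\sum_jd(b_j)\otimes a_j,&&\textstyle\sum_jb_j\otimes d(a_j)+1\otimes c(\rho);\\
&\mu(b,w)\otimes1-\mu(b,w')\otimes a+d(bw)\otimes1,&&b\otimes d(w)-bw'\otimes d(a);\\
&\iota(b,\rho,1)\otimes1+\textstyle\sum_j\big(\mu(bb_j,a_j)\otimes1+\mu(b,b_j)\otimes a_j\big),&&b\otimes c(\rho)+\textstyle\sum_jbb_j\otimes d(a_j);\\
&\iota(b,\rho,u)\otimes1-\iota(b,\rho,u')\otimes a-d(b\rho u)\otimes1,&&b\rho u'\otimes d(a).
\end{align*}}%
There is one exception. For $t=2$ and $\rho=pi-e$, the first line is replaced by
\begin{equation}\label{exception}
c(pi-e)\otimes(1-e),\qquad p\otimes\kappa-1\otimes c(e-e^2).
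\end{equation}
In each line, expanding both sides gives $(\partial\otimes1)\partial'=(1\otimes\partial)\partial''$. So $B$ is a short algebra. It does not depend on $n$.

\begin{prop}\label{star}
The algebra $B$ satisfies $(*)$.
\end{prop}

\begin{proof}
We unroll the stages to $t\ge1$. For $4r<t\le4r+4$, put $N_{t,0}=\Phi^r(N_n)$ and $N_{t,1}=\Phi^{r+1}(N_n)$. The elements of $V^1_t$ act as chain maps from stage $t-1$ to stage $t$. The boundary of every basis element of $V^2_t$ acts as zero, except for $\partial\kappa$, which has the null-homotopy $\eta$.

On $E=\bigoplus_{t\ge1,\,v}D(Be_{t,v})\otimes_kN_{t,v}[-t]$ we define a differential as a sum of three terms. The first is the differential of $N_{t,v}[-t]$. The second uses the comultiplication to split off the rightmost factor in $V^1$, and lets it act. The third splits off the rightmost factor in $V^2$, and lets it act by $(-1)^{t+1}\eta$ for $\kappa$ and by zero for the other basis elements. The symbol $\kappa$ occurs in the list for $V^3$ only in \eqref{exception}, and $p\eta=0$. Hence the square of the differential is zero. The dual $P=DE$ is a complex of graded projective $B$-modules, where stage $t$ is placed in internal degree $t-1$.

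We claim that the component of $E$ at each vertex of stage $t\ge4$ is acyclic. This component is the total complex of
$$V^3_t\otimes N_{t-3}\to V^2_t\otimes N_{t-2}\to V^1_t\otimes N_{t-1}\to N_t$$
at that vertex, together with the terms involving $\eta$. Pair $1\in V^1_t$ with $N_t$, each nontrivial path $w$ with $d(w)$, and each symbol of type $c$, $\mu$ or $\iota$ with its basis element of $V^3_t$. Order the pairs as follows: first the one for $1$, then those for $d(w)$ by $|w|$, then those for $c$, then those for $\mu(b,w)$ by $|w|$, and finally those for $\iota(b,\rho,u)$ by $|u|$. The formulas show that this order gives a filtration whose factors are cones of identity maps, with two exceptions.

The first exception is the vertex $1$ in stages $t\equiv1\pmod4$. There the whole component is
$$N\xrightarrow{\,1-e\,}N\xrightarrow{\ i\ }\Phi(N)$$
with the homotopy $\eta$, where $N=N_{t,0}$. Up to signs and shift, this is the cone of the identity of $\Phi(N)$. The second is the vertex $0$ in stages $t\equiv2\pmod4$. There the terms for $p$, $c(pi-e)$ and \eqref{exception} form a quotient complex, which is the same acyclic complex. The kernel of the quotient map is filtered as above. This proves the claim.

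So $P$ is quasi-isomorphic to $P/P_{\ge3}$, where the subscript refers to the internal degree. This quotient involves only the complexes $N_n$ and $\Phi(N_n)$ in stages $1,2,3$. It is therefore concentrated in homological degrees $0,\dots,3$. By \eqref{die}, the summands of $P$ with $t\le4n+4$ form a bounded subcomplex with acyclic quotient. Finally $B_0\otimes_BP=\bigoplus D(N_{t,v}[-t])$, and by \eqref{die} this has nonzero homology in internal degree $4n-4$. Since $n$ is arbitrary, $(*)$ holds.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Apply the construction of Section \ref{construction} to the algebra $B$ of Proposition \ref{star}. The resulting algebra $A$ has $\findim A=\infty$ by Theorem \ref{transfer}. Propositions \ref{repdim} and \ref{sources} give an algebra $\Lambda$ with $\rad^4\Lambda=0$, $\repdim\Lambda\le4$ and $\findim\Lambda=\infty$. By \cite{IT}, algebras of representation dimension at most three have finite finitistic dimension. Hence $\repdim\Lambda=4$.
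\end{proof}

\begin{proof}[Proof of Theorem \ref{tilt}]
Let $M$ be a basic generator-cogenerator of $\Lambda$ such that $\Gamma=\End_\Lambda(M)^{op}$ has global dimension $4$. By the Morita--Tachikawa correspondence, $\domdim\Gamma\ge2$, and $\widetilde Q=\Hom_\Lambda(M,D\Lambda)$ is projective-injective with $\End_\Gamma(\widetilde Q)^{op}\cong\Lambda$. By \cite[Sections 3.2 and 3.3]{NRTZ}, we have $\gldim\End_\Gamma(T_\cC)^{op}\le\gldim\Gamma$, and each of the conditions $\gldim\End_\Gamma(T_\cC)^{op}\le3$ and $\pd\tau T_\cC\le3$ implies $\findim\Lambda<\infty$. So both numbers are equal to $4$.
\end{proof}

\end{document}
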